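\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\mus}{\mu^\star}
\newcommand{\sH}{\mathsf H}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal rates for Wasserstein barycenters]{Optimal rates for Wasserstein barycenters and the failure of averaging in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well the Wasserstein barycenter of a random probability measure can be estimated from $n$ independent copies, when the error is compared with the variance $\sigma^2$ and nothing is assumed about densities or transport maps. For measures in a ball of radius $R$ in $\R^D$, with $D\ge3$ fixed, the minimax excess risk is of order $\sigma^2\min\{1,\sqrt{\log(R/\sigma)/n}\}$ once $R/\sigma$ exceeds a fixed power of $n$. A variance inequality alone yields the rate $\sigma^2D\log(nR/\sigma)/n$ for the squared distance. Both upper bounds extend to arbitrary ground spaces. The logarithm cannot be dropped: in $\R^3$, with fewer than $c\log(R/\sigma)$ observations, no estimator does appreciably better than a single observation, even under a variance inequality and with strongly convex and smooth Kantorovich potentials. Changing the definition of the mean does not help. No notion of mean on $\cP_2(\R^3)$ satisfies the Euclidean bound $C\sigma^2/n$, or any uniform law of large numbers at the scale of the variance.
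\end{abstract}

\maketitle

\section{Introduction}

Averaging is useful because it reduces noise by a factor that is known in advance. Let $X,X_1,\dots,X_n$ be i.i.d.\ in a Hilbert space, with variance $\sigma^2$, and let $\bar X$ be the average of the $X_i$. Then
\begin{equation}\label{eq:hilbert}
\E|\bar X-\E X|^2=\frac{\sigma^2}{n}\qquad\text{and}\qquad \E|\bar X-X|^2-\sigma^2=\frac{\sigma^2}{n}.
\end{equation}
The first identity measures an estimation error and the second an excess risk. In both, the law of $X$ enters through its variance only.

This paper asks what remains of \eqref{eq:hilbert} when the observations are probability measures, compared in the Wasserstein distance. We show that very general substitutes hold at the price of a logarithmic factor, and that from dimension three on this price has to be paid.

\subsection{Wasserstein barycenters}

Let $(X,d)$ be a Polish metric space and let $(\cP_2(X),W_2)$ be its quadratic Wasserstein space. A \emph{population} is a distribution $P\in\cP_2(\cP_2(X))$. Its variance functional and its variance are
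\[
F_P(\mu)=\int W_2^2(\mu,\nu)\ud P(\nu),\qquad \sigma^2=\sigma^2(P)=\inf_\mu F_P(\mu).
\]
A minimizer $\mus$ is a \emph{barycenter} \cite{AC}. One exists when $X$ is compact, and when $X=\R^D$ \cite{LL}. We observe i.i.d.\ measures $\nu_1,\dots,\nu_n$ with law $P$. An \emph{estimator} $\hat\mu$ is any measurable, possibly randomized, function of the observations with values in $\cP_2(X)$. Its \emph{excess risk} is $\E F_P(\hat\mu)-\sigma^2$.

Barycenters need not be unique, and near a population with several barycenters they cannot be estimated uniformly \cite{HEH}. The standard way to exclude this is a \emph{variance inequality}: for some $k\in(0,1]$,
\begin{equation}\label{eq:vi}
F_P(\mu)-\sigma^2\ge k\,W_2^2(\mu,\mus)\qquad\text{for all }\mu\in\cP_2(X).
\end{equation}

Ahidar-Coutrix, Le Gouic and Paris \cite{ALP} obtained rates for the empirical barycenter under \eqref{eq:vi}. Over $\R^D$ their exponent tends to zero as $D$ grows. Le Gouic, Paris, Rigollet and Stromme \cite{LPRS} recovered the first identity in \eqref{eq:hilbert}, as an inequality with constant $4/(1-\beta+\alpha)^2$, under a much stronger hypothesis. They require each $\nu$ in the support of $P$ to be the image of $\mus$ under the gradient of an $\alpha$-strongly convex and $\beta$-smooth potential, with $\beta-\alpha<1$. This implies \eqref{eq:vi} with $k=1-\beta+\alpha$. Under bounds on densities instead, Carlier, Delalande and M\'erigot \cite{CDM} proved the rate $n^{-1/30}$ in $W_2$. It is natural to ask whether \eqref{eq:vi} alone permits a parametric rate, and whether $\sigma^2$ remains the right constant.

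We mention some related work. Parametric rates are known for Gaussian populations \cite{KSS} and in spaces with curvature bounded above (see \cite{BBS}). For barycenters on a fixed finite support, stochastic mirror descent gives an excess risk proportional to the squared diameter, rather than to $\sigma^2$ \cite{Dv}. Estimating the barycenter of finitely many measures from point samples is a different problem (see \cite{LZC}).

\subsection{Overview of the results}

Throughout, $c$ and $C$ denote positive universal constants. For $A\ge2$, let $\cC_D(A)$ be the class of populations over $\R^D$ such that
\[
\iint|y|^4\ud\nu(y)\ud P(\nu)\le1\qquad\text{and}\qquad\sigma(P)\ge1/A.
\]
After a translation and a dilation, this covers every population of measures on a ball of radius $R$ with $R/\sigma\le A$. The measures may be discrete or singular. Our main theorem follows from Theorem~\ref{thm:master} and Section~\ref{sec:wires}.

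\begin{thm}[Main theorem]\label{thm:main}
Let $D,n\ge1$ and $A\ge2$.
\begin{enumerate}
\item There is an estimator such that, for every $P\in\cC_D(A)$,
\[
\E F_P(\hat\mu)-\sigma^2\le C\sigma^2\min\Big\{1,\sqrt{\tfrac{D\log(nA)}{n}}\Big\}.
\]
\item For each $k\in(0,1]$ there is an estimator such that, for every $P\in\cC_D(A)$ satisfying \eqref{eq:vi},
\[
\E W_2^2(\hat\mu,\mus)\le\frac{CD\log(nA)}{k^2}\cdot\frac{\sigma^2}{n}.
\]
\item If $D\ge3$ and $A\ge Cn^8$, then for every estimator there is $P\in\cC_D(A)$ with
\[
\E F_P(\hat\mu)-\sigma^2\ge c\,\sigma^2\min\Big\{1,\sqrt{\tfrac{\log A}{n}}\Big\}.
\]
\end{enumerate}
\end{thm}

Parts (1) and (3) identify the minimax excess risk in each dimension $D\ge3$. Part (2) removes the curse of dimensionality under \eqref{eq:vi} alone. One might expect that its logarithm is an artifact, at least in low dimension and for regular potentials. It is not.

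\begin{thm}\label{thm:regular}
For every $\eps>0$ there is $c_\eps>0$ with the following property. Let $D\ge3$ and $n\le c_\eps\log A$. For every estimator there is a finitely supported $P\in\cC_D(A)$ such that:
\begin{enumerate}
\item the variance inequality \eqref{eq:vi} holds with $k=10^{-4}$;
\item each $\nu$ in the support of $P$ is the image of $\mus$ under the gradient of a $10^{-4}$-strongly convex and $10^4$-smooth function;
\item $\E W_2^2(\hat\mu,\mus)\ge(1-\eps)\sigma^2$.
\end{enumerate}
\end{thm}

The trivial estimator $\hat\mu=\nu_1$ has error exactly $\sigma^2$. Under \eqref{eq:vi} with $k=10^{-4}$, the sample size at which averaging begins to help is therefore of order $\log A$, for each fixed $D\ge3$. The theorem also shows that a restriction on $\alpha$ and $\beta$ is indispensable in \cite{LPRS}, already in $\R^3$, and for a reason unrelated to uniqueness of the barycenter.

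The last result shows that the obstruction lies in the space and not in the definition of the barycenter.

\begin{thm}\label{thm:nomean}
Let $D\ge3$ and $n\ge1$. Take suprema over finitely supported populations with $\sigma>0$, and infima over all estimators.
\begin{enumerate}
\item $\inf_{\hat\mu}\sup_P\E F_P(\hat\mu)/\sigma^2=2$, and the infimum is attained by $\hat\mu=\nu_1$.
\item Let $B$ be any map from finitely supported populations to $\cP_2(\R^D)$ such that $F_P(B(P))\le C_0\sigma^2(P)$ for some constant $C_0$ and all $P$. Then
\[
\inf_{\hat\mu}\sup_P\E W_2^2(\hat\mu,B(P))/\sigma^2\ge1.
\]
\end{enumerate}
\end{thm}

To see what (2) excludes, let $P_n$ be the empirical distribution. Suppose that $B(\delta_\nu)=\nu$ for all $\nu$, and that $\E W_2^2(B(P_n),B(P))\le a_n\sigma^2$ for all $P$ and $n$, with finite constants $a_n$. The case $n=1$ is the hypothesis of (2). Hence $a_n\ge1$ for every $n$.

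Our upper bounds use a proximal estimator, and we make no claim about the empirical barycenter under \eqref{eq:vi} alone. We do not determine the best dependence on $D$, or whether the logarithm in Theorem~\ref{thm:main}(2) persists when $n$ is much larger than $\log A$. For $D=1$ the Wasserstein space is isometric to a convex subset of a Hilbert space, so \eqref{eq:hilbert} holds exactly. Whether the lower bounds hold for $D=2$ is left open.

\section{Couplings and entropy}

\subsection{Preliminaries}

The map $\mu\mapsto W_2^2(\mu,\nu)$ is convex under mixtures, and hence so is $F_P$. The lower bounds use three more known facts.

The first expresses the nonnegative curvature of $\cP_2(\R^D)$ \cite{St}. If $U,U',V$ are random elements of $\cP_2(\R^D)$, and $U,U'$ are i.i.d.\ conditionally on $V$, then
\begin{equation}\label{eq:sturm}
\E W_2^2(U,U')\le2\,\E W_2^2(U,V).
\end{equation}
Indeed, draw $x$ from $V$ and transport it optimally, with independent randomness, to $y\sim U$ and to $y'\sim U'$. Given $(V,x)$, the points $y,y'$ are i.i.d., so $\E|y-y'|^2\le2\E|y-x|^2$. The same holds if we condition on any variable that determines $V$.

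The second is the snowflake theorem of Andoni, Naor and Neiman \cite[Theorem 1]{ANN}. For every finite metric space $(Y,\rho)$ and $\eps>0$, there is a map $\iota:Y\to\cP_2(\R^3)$ with
\begin{equation}\label{eq:ann}
\rho(y,y')\le W_2^2(\iota(y),\iota(y'))\le(1+\eps)\rho(y,y').
\end{equation}

The third is the interpolation theorem of Taylor, Hendrickx and Glineur \cite{THG}. Let $0\le\alpha<\beta$, and let $(x_a,y_a,f_a)$ be finitely many triples in $\R^D\times\R^D\times\R$. There is an $\alpha$-strongly convex and $\beta$-smooth $\varphi$ with $\varphi(x_a)=f_a$ and $\nabla\varphi(x_a)=y_a$ if and only if, for all $a,a'$,
\begin{equation}\label{eq:thg}
f_{a'}-f_a-\langle y_a,\Delta x\rangle\ge\frac{\alpha|\Delta x|^2+\beta^{-1}|\Delta y|^2-2\alpha\beta^{-1}\langle\Delta x,\Delta y\rangle}{2(1-\alpha/\beta)},
\end{equation}
where $\Delta x=x_{a'}-x_a$ and $\Delta y=y_{a'}-y_a$.

\subsection{A multiscale entropy}\label{sec:entropy}

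Our estimator moves each particle $x$ of a base measure to a random destination. Different particles may have to travel very different distances. We therefore need an entropy that charges a move of length $r$ about $r^2$ times a logarithm, and that still controls transport costs. We use a weighted conditional entropy of the kind introduced by Coester and Lee \cite{CL} for metrical task systems.

Fix $0<\delta<R$ and a finite set $Z\subset X$ whose nonzero distances lie in $(\delta,R]$. Set
\[
m=\lceil\log_2(R/\delta)\rceil,\qquad\Lambda=m+\log|Z|,\qquad r_j=2^{1-j}R.
\]
Fix $x\in Z$. The shells $Z_j=\{z\in Z:r_j/2<d(x,z)\le r_j\}$, for $1\le j\le m$, partition $Z\setminus\{x\}$. For a probability vector $\xi$ on $Z$, define
\[
p_j=\xi\{z:d(x,z)\le r_j\},\qquad q_j(z)=\frac{\xi(z)}{p_j}\quad(z\in Z_j),\qquad q_j(*)=\frac{p_{j+1}}{p_j}.
\]
Then $q_j$ is a probability vector on $Z_j\cup\{*\}$. To sample from $\xi$, draw independent symbols $c_j\sim q_j$ and return the first one different from $*$, or $x$ if there is none.

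With $\kl(a|b)=a\log(a/b)-a+b$, define for positive $\xi$ and arbitrary $\xi'$
\begin{equation}\label{eq:H}
\sH_x(\xi'|\xi)=\sum_{j=1}^mr_j^2\,p_j'\Big[m\,\kl\big(q_j'(*)|q_j(*)\big)+\sum_{z\in Z_j}\kl\big(q_j'(z)|q_j(z)\big)\Big].
\end{equation}
Primes refer to $\xi'$, and terms with $p_j'=0$ vanish. The function $\psi(u,p)=u\log(u/p)$ is jointly convex, and its Bregman divergence is $p'\,\kl(u'/p'\,|\,u/p)$. Hence $\sH_x$ is the Bregman divergence of the convex function
\[
\Phi_x(\xi)=\sum_jr_j^2\Big[m\,\psi(p_{j+1},p_j)+\sum_{z\in Z_j}\psi(\xi(z),p_j)\Big].
\]
Finally, put $e_x(\xi)=\sum_z\xi(z)d^2(x,z)$.

\begin{lem}\label{lem:entropy}
\leavevmode
\begin{enumerate}
\item There is a positive probability vector $\pi_x$ such that $e_x(\pi_x)\le\delta^2$ and, for all $\xi$,
\[
\sH_x(\xi|\pi_x)\le10\Lambda\,e_x(\xi)+3\delta^2.
\]
\item Any two positive probability vectors $\xi,\xi'$ have a coupling $(z,z')$ such that
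\[
\E\big[(\E[d(z,z')\mid z'])^2\big]\le16\,\sH_x(\xi'|\xi),\qquad
\E d^2(z,z')\le12\sqrt{\sH_x(\xi'|\xi)\,\big(e_x(\xi)+e_x(\xi')\big)}.
\]
\end{enumerate}
\end{lem}

The first bound in (2) is a multiscale form of Marton's transport inequality \cite{Ma}.

\begin{proof}
(1) Define $\pi_x$ by $q_j(z)=4^{-m}/|Z|$ for $z\in Z_j$. Then $a_j:=1-q_j(*)\le4^{-m}$ and $e_x(\pi_x)\le4^{-m}R^2\le\delta^2$. By convexity it suffices to treat a point mass $\xi$ at some $z$. A level $j$ with $d(x,z)\le r_j/2$ contributes
\[
r_j^2\big[m\,\kl(1|1-a_j)+a_j\big]\le r_j^2(ma_j^2+a_j)\le2\cdot4^{-m}r_j^2
\]
to \eqref{eq:H}. These terms sum to at most $3\delta^2$. If $z\in Z_j$, level $j$ contributes at most
\[
r_j^2\big[m+\log(4^m|Z|)\big]\le4(1+\log4)\Lambda\,d^2(x,z)\le10\Lambda\,d^2(x,z),
\]
and the later levels contribute nothing.

(2) Let $(c_j,c_j')$ be maximal couplings of $q_j$ and $q_j'$, independent across $j$. Build $z$ and $z'$ from them by the sampling rule above. If $z\ne z'$, let $j$ be the first level with $(c_j,c_j')\ne(*,*)$. Then $c_j\ne c_j'$ and $d(z,z')\le2r_j$.

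Given $c_j'=c$, the event $c_j\ne c_j'$ has probability $\theta_j(c)=(1-q_j(c)/q_j'(c))_+$. For $z'\in Z_l$ we obtain
\[
\E[d(z,z')\mid z']\le2\sum_{j<l}r_j\theta_j(*)+2r_l\theta_l(z').
\]
For $z'=x$ the sum runs over all $j$ and the last term is absent. Square, apply the Cauchy--Schwarz inequality and integrate:
\[
\E\big[(\E[d(z,z')\mid z'])^2\big]\le8\sum_jr_j^2p_j'\Big[m\,q_j'(*)\theta_j(*)^2+\sum_{z\in Z_j}q_j'(z)\theta_j(z)^2\Big].
\]
The first bound follows from $\kl(a|b)\ge(a-b)^2/(2\max(a,b))$.

Both sequences consist of stars before level $j$ with probability at most $\min(p_j,p_j')$. They differ at level $j$ with probability at most $\sum_{z\in Z_j}|q_j(z)-q_j'(z)|$. Using $|a-b|^2\le2\kl(a|b)(a+b)$, we get
\begin{align*}
\E d^2(z,z')&\le4\sum_j\sum_{z\in Z_j}r_j^2\min(p_j,p_j')\,|q_j(z)-q_j'(z)|\\
&\le4\sqrt{2\sH_x(\xi'|\xi)}\,\Big(\sum_j\sum_{z\in Z_j}r_j^2\big(\xi(z)+\xi'(z)\big)\Big)^{1/2}.
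\end{align*}
Since $r_j\le2d(x,z)$ on $Z_j$ and $8\sqrt2\le12$, this is the second bound.
\end{proof}

\section{Upper bounds}

We keep the notation of Section~\ref{sec:entropy}. No curvature assumption is made on $X$, and the observations need not be supported on $Z$.

\subsection{An oracle inequality}

Fix a probability measure $\mu_0$ on $Z$. A \emph{kernel} $\gamma=(\gamma_x)$ assigns a probability vector on $Z$ to each $x$ in the support of $\mu_0$. Write
\[
\mu_\gamma=\sum_x\mu_0(x)\gamma_x,\qquad e(\gamma)=\sum_x\mu_0(x)e_x(\gamma_x),\qquad\sH(\gamma'|\gamma)=\sum_x\mu_0(x)\sH_x(\gamma_x'|\gamma_x).
\]
Given a step size $\eta$, start from $\gamma^1=(\pi_x)$ and set
\begin{equation}\label{eq:update}
\gamma^{t+1}=\mathop{\mathrm{argmin}}_\gamma\Big\{W_2^2(\mu_\gamma,\nu_t)+144\eta\,e(\gamma)+\frac1\eta\sH(\gamma|\gamma^t)\Big\},\qquad\bar\mu=\frac1n\sum_{t=1}^n\mu_{\gamma^t}.
\end{equation}
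Each step is a finite-dimensional convex program.

\begin{thm}[Oracle inequality]\label{thm:oracle}
Let $1/n\le\eta\le1$. For every population $P$ and every probability measure $\mu$ on $Z$,
\[
\E F_P(\bar\mu)\le(1+32\eta)\Big[F_P(\mu)+\Big(144\eta+\frac{10\Lambda}{\eta n}\Big)W_2^2(\mu_0,\mu)+75\delta^2\Big].
\]
\end{thm}

\begin{proof}
Write $\ell_t(\gamma)=W_2^2(\mu_\gamma,\nu_t)$, $e_t=e(\gamma^t)$ and $H_t=\sH(\gamma^{t+1}|\gamma^t)$.

A minimizer in \eqref{eq:update} exists by compactness. If $\gamma^t$ is positive, so is every minimizer. Otherwise some term $\psi(u,p)$ has $u=0<p$ at the minimizer, and has derivative $-\infty$ in the direction of $\gamma^t$. All other terms are convex, so moving in this direction would lower the objective. The first-order condition at a positive minimizer gives the usual three-point inequality \cite{CT}: for every kernel $\gamma$,
\begin{equation}\label{eq:three}
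\ell_t(\gamma^{t+1})+144\eta\,e_{t+1}+\frac{H_t}{\eta}\le\ell_t(\gamma)+144\eta\,e(\gamma)+\frac{\sH(\gamma|\gamma^t)-\sH(\gamma|\gamma^{t+1})}{\eta}.
\end{equation}
In particular the minimizer is unique.

Next we compare $\ell_t(\gamma^t)$ with $\ell_t(\gamma^{t+1})$. Draw $x\sim\mu_0$, and then $(z,z')$ from the coupling of $\gamma_x^t$ and $\gamma_x^{t+1}$ in Lemma~\ref{lem:entropy}(2). Draw $y$ given $z'$ from an optimal plan between $\mu_{\gamma^{t+1}}$ and $\nu_t$, independently of $(x,z)$. Then $\ell_t(\gamma^t)\le\E(d(z',y)+d(z,z'))^2$. In the cross term, condition on $(x,z')$ and apply the Cauchy--Schwarz inequality. This gives
\begin{align*}
\ell_t(\gamma^t)&\le\ell_t(\gamma^{t+1})+8\sqrt{\ell_t(\gamma^{t+1})H_t}+12\sqrt{H_t(e_t+e_{t+1})}\\
&\le(1+32\eta)\Big[\ell_t(\gamma^{t+1})+\frac{H_t}{\eta}+72\eta(e_t+e_{t+1})\Big].
\end{align*}
Sum over $t$ and use \eqref{eq:three}:
\[
\sum_{t=1}^n\ell_t(\gamma^t)\le(1+32\eta)\Big[\sum_{t=1}^n\ell_t(\gamma)+144\eta n\,e(\gamma)+\frac{\sH(\gamma|\gamma^1)}{\eta}+72\eta\,e_1\Big].
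\]
Let $\gamma$ be the kernel of an optimal plan from $\mu_0$ to $\mu$, so that $e(\gamma)=W_2^2(\mu_0,\mu)$. Lemma~\ref{lem:entropy}(1) gives $\sH(\gamma|\gamma^1)\le10\Lambda e(\gamma)+3\delta^2$ and $e_1\le\delta^2$. Since $\gamma^t$ is independent of $\nu_t$, we have $\E\ell_t(\gamma^t)=\E F_P(\mu_{\gamma^t})$. Divide by $n$ and use the convexity of $F_P$.
\end{proof}

\subsection{A master theorem for arbitrary ground spaces}

The entropy term in Theorem~\ref{thm:oracle} shrinks as the base measure approaches the barycenter. Under a variance inequality we exploit this by restarting, a standard device in stochastic optimization \cite{HK}.

\begin{thm}\label{thm:master}
Consider populations $P$ with $\sigma\ge n\delta$ that have a barycenter $\mus$ within distance $2\delta$ of a probability measure on $Z$.
\begin{enumerate}
\item There is an estimator such that, for all these $P$,
\[
\E F_P(\hat\mu)-\sigma^2\le C\sigma^2\min\{1,\sqrt{\Lambda/n}\}.
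\]
\item For each $k\in(0,1]$ there is an estimator such that, for all these $P$ that satisfy \eqref{eq:vi},
\[
\E W_2^2(\hat\mu,\mus)\le\frac{C\Lambda\sigma^2}{k^2n}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mu$ be a measure on $Z$ with $W_2(\mu,\mus)\le2\delta$. Then
\[
F_P(\mu)+75\delta^2\le(\sigma+2\delta)^2+75\delta^2\le\sigma^2(1+83/n).
\]
Let $\mu_0$ be the image of $\nu_1$ under a nearest-point map onto $Z$. Then $W_2(\mu_0,\nu_1)\le W_2(\mu,\nu_1)$, so $\E W_2^2(\mu_0,\mu)\le4F_P(\mu)\le36\sigma^2$.

(1) If $n-1<\Lambda$, return $\nu_1$, for which $\E F_P(\nu_1)\le4\sigma^2$. Otherwise apply Theorem~\ref{thm:oracle}, conditionally on $\nu_1$, to the other $n-1$ observations with $\eta=\sqrt{\Lambda/(n-1)}$.

(2) Let $n_1=\lceil2\cdot10^6\Lambda/k^2\rceil$. If $n\le n_1$, return $\nu_1$, whose error is $\sigma^2$. Otherwise put $n_i=2^{i-1}n_1$ and $\eta_i=320\Lambda/(kn_i)$. Let $\mu_i$ be the output of \eqref{eq:update} with base measure $\mu_{i-1}$, step size $\eta_i$ and $n_i$ fresh observations. These choices ensure that
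\[
(1+32\eta_i)\Big(144\eta_i+\frac{10\Lambda}{\eta_in_i}\Big)\le\frac k8.
\]
Let $a_i=\E W_2^2(\mu_i,\mus)$. Theorem~\ref{thm:oracle} and \eqref{eq:vi} give
\[
ka_i\le\frac k8(2a_{i-1}+8\delta^2)+C\sigma^2\Big(\eta_i+\frac1n\Big),\qquad\text{hence}\qquad a_i\le\frac{a_{i-1}}4+\frac{C\Lambda\sigma^2}{k^2n_i}.
\]
Since $a_0\le C\sigma^2$ and $n_i=2n_{i-1}$, induction yields $n_ia_i\le C\Lambda\sigma^2/k^2$, with a larger $C$. Return $\mu_i$ for the last $i$ with $n_1+\dots+n_i\le n-1$. For this index, $n_i\ge n/4$.
\end{proof}

If $X$ is compact, a maximal $\delta$-separated set $Z$ satisfies the approximation hypothesis for every $P$. Up to the number of scales, $\Lambda$ is then the metric entropy of the ground space, not that of the Wasserstein space.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Draw $\nu\sim P$, and then $(x,y)$ from an optimal plan between $\mus$ and $\nu$. The point $x$ is independent of $\nu$. Replacing $x$ by $\E[y\mid x]$ cannot lower the cost, so $x=\E[y\mid x]$. By Jensen's inequality, $\int|x|^4\ud\mus\le1$. Take $\delta=1/(nA)$ and let $Z$ be a maximal $\delta$-separated subset of the ball of radius $1/\delta$. Since $\int_{|x|>1/\delta}|x|^2\ud\mus\le\delta^2$, the measure $\mus$ is within $2\delta$ of a measure on $Z$. A volume comparison gives $\Lambda\le CD\log(nA)$, and Theorem~\ref{thm:master} applies.
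\end{proof}

\section{Lower bounds in dimension three}

All populations below live in $\R^3\subset\R^D$, while estimators may take any value in $\cP_2(\R^D)$. The basic device comes from \cite{ANN}. Along a chain of equally spaced atoms of equal mass, one atom's worth of mass can be moved from end to end by shifting every atom one step. The quadratic cost is then linear in the length of the chain. We call such a chain a \emph{wire}. In three dimensions, wires can realize any graph.

\subsection{The excess risk}\label{sec:wires}

The next lemma realizes a finite decision problem, with any loss close to $1$, as a barycenter problem. The main point is that no measure outside the construction does appreciably better. Put $c_0=1/32$.

\begin{lem}\label{lem:simulation}
Let $\Omega$ and $I$ have at most $G$ elements, let $\ell:\Omega\times I\to[1-c_0,1+c_0]$, and let $0<\tau\le c_0$. There are measures $(\mu_\omega)_{\omega\in\Omega}$ and $(\nu_i)_{i\in I}$ on the unit ball of $\R^3$, and a number $\lambda\ge c\tau^4/G^6$, such that:
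\begin{enumerate}
\item $W_2^2(\mu_\omega,\nu_i)\le\lambda\,\ell(\omega,i)$ for all $\omega$ and $i$;
\item for every probability vector $Q$ on $I$ with $\max_iQ(i)\le\tau/4$, and every $\mu\in\cP_2(\R^D)$,
\[
\sum_iQ(i)W_2^2(\mu,\nu_i)\ge(1-5\tau)\,\lambda\min_\omega\sum_iQ(i)\ell(\omega,i).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We work in $[0,1]^3$ and dilate by $1/2$ at the end. Choose injective labels $\omega\mapsto s_\omega$ and $i\mapsto s_i'$ in $\{1/G,2/G,\dots,1\}$. The wire $(\omega,i)$ is the segment
\[
w_{\omega i}(t)=\big((1-t)s_\omega,\ ts_i',\ t\big),\qquad0\le t\le1.
\]
It joins $o_\omega=(s_\omega,0,0)$ to $b_i=(0,s_i',1)$, and its length $L_{\omega i}$ lies in $[1,\sqrt3]$. Distinct wires meet only at endpoints. Let $K=\lceil2^{11}G^2/\tau^2\rceil$, and cut the wire into $K_{\omega i}=\lceil KL_{\omega i}^2/\ell(\omega,i)\rceil$ equal steps. Let $S$ be the set of all cut points and endpoints, called sites, and let $N=|S|+1$. Define
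\[
\mu_\omega=\frac1N\Big(\delta_{o_\omega}+\sum_{a\in S}\delta_a\Big),\qquad\nu_i=\frac1N\Big(\delta_{b_i}+\sum_{a\in S}\delta_a\Big),\qquad\lambda=\frac1{KN}.
\]
Since $N\le6G^2K$, we have $\lambda\ge c\tau^4/G^6$. Shifting along the wire costs $L_{\omega i}^2/(NK_{\omega i})$, which proves (1).

For (2) we construct dual potentials. Put $\bar\ell(\omega)=\sum_iQ(i)\ell(\omega,i)$ and $\ell^*=\min\bar\ell$. Let $\chi$ equal $0$ on $[0,\tau]$, equal $1$ on $[1-\tau,1]$, and be affine in between. Define $\varphi_i:S\to\R$ by
\[
\varphi_i(w_{\omega j}(t))=\frac{1-4\tau}{K}\Big[(1-\chi(t))\big(\ell(\omega,i)-\bar\ell(\omega)\big)+\chi(t)\,\ell^*\big(Q(j)-\one_{i=j}\big)\Big].
\]
This is consistent at the endpoints, and $\sum_iQ(i)\varphi_i=0$. We claim that for every site $a=w_{\omega j}(t)$ and every site $b$,
\begin{equation}\label{eq:slopes}
|\varphi_i(a)-\varphi_i(b)|\le\begin{cases}(1-\tau)|a-b|^2&\text{if }i=j,\\ \frac18|a-b|^2&\text{if }i\ne j.\end{cases}
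\end{equation}
Since $|\varphi_i|\le2/K$, this holds when $|a-b|\ge\tau/(8G)$. So let $b=w_{\omega'j'}(t')$ be closer than that. Comparing coordinates gives
\[
|t-t'|\le|a-b|,\qquad(1-t)|s_\omega-s_{\omega'}|\le2|a-b|,\qquad t|s_j'-s_{j'}'|\le2|a-b|.
\]
If $\omega\ne\omega'$, then $t>1-\tau/4$, so $j=j'$ and $\chi(t)=\chi(t')=1$. If $j\ne j'$, then likewise $\omega=\omega'$ and $\chi(t)=\chi(t')=0$. In both cases $\varphi_i(a)=\varphi_i(b)$.

It remains to treat two sites of the same wire. Let $\Delta$ be the total change of the bracket along this wire. Then $|\Delta|\le3c_0$ if $i\ne j$. If $i=j$, then
\[
\Delta=-\ell(\omega,j)+(\bar\ell(\omega)-\ell^*)+\ell^*Q(j)\in[-\ell(\omega,j),0].
\]
The sites are at least one step apart, so
\[
\frac{|\varphi_i(a)-\varphi_i(b)|}{|a-b|^2}\le\frac{1-4\tau}{1-2\tau}\cdot\frac{|\Delta|K_{\omega j}}{KL_{\omega j}^2}\le(1-2\tau)\Big(1+\frac2K\Big)\frac{|\Delta|}{\ell(\omega,j)}\le(1-\tau)\frac{|\Delta|}{\ell(\omega,j)}.
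\]
This proves \eqref{eq:slopes}.

Let $\psi_i(x)=\min_{b\in S}\{|x-b|^2+\varphi_i(b)\}$ for $x\in\R^D$. Let $a=w_{\omega j}(t)$ be a site nearest to $x$, at distance $r$. Every site $b$ satisfies $|a-b|\le2|x-b|$ and $(1-\tau)|a-b|^2\le|x-b|^2+r^2/\tau$. By \eqref{eq:slopes},
\[
\psi_i(x)\ge\varphi_i(a)+r^2/2\quad(i\ne j),\qquad\psi_j(x)\ge\varphi_j(a)-r^2/\tau.
\]
As $Q(j)\le\tau/4$, it follows that $\sum_iQ(i)\psi_i\ge0$ on $\R^D$. Since $W_2^2(\mu,\nu_i)\ge\int\psi_i\ud\mu-\int\varphi_i\ud\nu_i$, we conclude that
\[
\sum_iQ(i)W_2^2(\mu,\nu_i)\ge-\frac1N\sum_iQ(i)\varphi_i(b_i)=(1-4\tau)\lambda\ell^*\sum_iQ(i)(1-Q(i))\ge(1-5\tau)\lambda\ell^*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Set
\[
h=\min\{n,\lfloor\tfrac16\log_2A\rfloor\},\qquad\eps=\sqrt{h/(6n)},\qquad\tau=c_0\eps/20,\qquad J=\lceil4/\tau\rceil.
\]
Apply Lemma~\ref{lem:simulation} with $\Omega=\{\pm1\}^h$, $I=[h]\times\{\pm1\}\times[J]$ and $\ell(\omega,(g,u,j))=1-c_0u\omega_g$. Let $P_\omega$ give mass $(1+\eps u\omega_g)/(2hJ)\le\tau/4$ to $\nu_{(g,u,j)}$. By the lemma,
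\[
\lambda/2\le\sigma^2(P_\omega)\le\lambda(1-c_0\eps).
\]
Here we may take $G\le C2^hn$, and $\tau\ge c/\sqrt n$. So $1/\sigma\le C8^hn^4\le A$, provided the constant in the hypothesis on $A$ is large enough. Thus $P_\omega\in\cC_D(A)$.

Draw $\omega$ uniformly, and let $\bar\omega$ be its conditional expectation given the sample. The number $\E|\bar\omega_g|$ is the total variation distance between the laws of the sample given $\omega_g=1$ and given $\omega_g=-1$. Flipping one coordinate of $\omega$ produces a Kullback--Leibler divergence of $\frac nh\eps\log\frac{1+\eps}{1-\eps}\le3n\eps^2/h=\frac12$. By Pinsker's inequality, $\E|\bar\omega_g|\le\frac12$.

Now apply Lemma~\ref{lem:simulation}(2) to $\mu=\hat\mu$, with $Q$ the conditional law of the index of a new observation given the sample. This gives
\[
\E F_{P_\omega}(\hat\mu)\ge(1-5\tau)\lambda\Big(1-\frac{c_0\eps}{h}\sum_g\E|\bar\omega_g|\Big)\ge\lambda\Big(1-\frac34c_0\eps\Big).
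\]
For some $\omega$ the excess risk is therefore at least $c_0\eps\lambda/4\ge c_0\eps\sigma^2/4$.
\end{proof}

\subsection{Regular potentials}

For Theorem~\ref{thm:regular} we need to know the barycenter exactly. We therefore let the wires branch off one at a time, at an angle of $60$ degrees. At such a junction, two routes separate into positions that are exactly one step apart.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $\tau>0$ be small, depending only on $\eps$. Put $h=160n+\lceil1/\tau\rceil$ and $q=2^{160}$. A word of $[q]^h$ agrees in more than $h/80$ places with at most $2^hq^{h-h/80}=2^{-h}q^h$ words. A greedy choice therefore gives a set $\Omega\subset[q]^h$ of $2^h$ words, any two of which agree in at most $h/80$ places. Let $I=[h]\times[q]$. We say that $\omega$ is incident to the $h$ elements $(g,\omega_g)$ of $I$. Let $G=\max(|\Omega|,|I|)$.

\smallskip\emph{Step 1: the network.} Number the words by $u\in[G]$ and the elements of $I$ by $v\in[G]$. Let $H=\lceil4G/\tau\rceil$. The \emph{bus} of word number $u$ is the segment from its \emph{root} $(0,4u,-\sqrt3)$ to $(4G,4u,-\sqrt3)$. The bus of element number $v$ is the segment from its root $(4v,0,H+\sqrt3)$ to $(4v,4G,H+\sqrt3)$. For each incident pair, join the two buses by the polygonal wire through
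\[
(4v-1,4u,-\sqrt3),\quad(4v,4u,0),\quad(4v,4u,H),\quad(4v,4u-1,H+\sqrt3).
\]
Cut the buses at the ends of the wires, which we call junctions. We obtain segments of integer length, and two of them either share an endpoint or are at distance at least $1$. At a junction, the wire makes an angle of $60$ degrees with the part of the bus leading away from the root. All other angles are at least $120$ degrees.

Dilate the picture by $K=4(H+4)$. Each wire now has length $L=K(H+4)=K^2/4$, and each bus has length at most $\tau L$. The \emph{sites} are the points of each segment at integer distance from its ends. Join consecutive sites by an edge. At each junction, also join the next site of the bus to the next site of the wire, which creates an equilateral triangle. All edges have length $1$. If $\rho$ is the graph distance, then
\begin{equation}\label{eq:net}
|a-b|^2\ge\tfrac54\min\{\rho(a,b),3L\}\qquad\text{whenever }\rho(a,b)\ge2.
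\end{equation}
This is clear on a single segment. For disjoint segments, $|a-b|^2\ge K^2=4L$. Now let $a,b$ be $s,t\ge1$ steps from a common endpoint. For an angle of at least $120$ degrees, $|a-b|^2\ge\frac34(s+t)^2\ge\frac32\rho$. For an angle of $60$ degrees, $\rho\le s+t-1$, and $s^2+t^2-st\ge\frac54(s+t-1)$ whenever $s+t\ge3$.

Let $S$ be the set of sites other than roots, and let $N=|S|+1$. Let $\mu_\omega$ be uniform on the set $S_\omega$ consisting of $S$ and the root of $\omega$. Let $\nu_i$ be uniform on $S$ together with the root of $i$. The population $P_\omega$ is uniform on the $h$ measures $\nu_i$ with $i$ incident to $\omega$.

Fix $\omega$ until Step 5, and write $i_g=(g,\omega_g)$. Let $\Gamma_g$ be the path from the root of $\omega$ to the root of $i_g$ along their two buses and their wire. Let $T_g$ shift each site of $\Gamma_g\cap S_\omega$ one step forward and fix the rest of $S_\omega$. It is a bijection from $S_\omega$ onto the support of $\nu_{i_g}$. It moves points by at most $1$, so it distorts distances by a factor of at most $3$. Define
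\[
\bar T=\frac1h\sum_gT_g,\qquad\mus_\omega=\bar T_\#\mu_\omega.
\]

For $g\ne g'$, the two paths separate at a junction $a_0$, and $T_{g'}a_0$ is adjacent to $T_ga_0$. Let $\Gamma_{g'g}$ be the oriented path that follows $\Gamma_{g'}$ backward from the root of $i_{g'}$ to $T_{g'}a_0$, crosses to $T_ga_0$, and then follows $\Gamma_g$. For each $a\in S_\omega$, either $T_{g'}a=T_ga$, or $(T_{g'}a,T_ga)$ is a forward edge of $\Gamma_{g'g}$. Every forward edge arises in this way.

\smallskip\emph{Step 2: a potential for each pair.} For $g\ne g'$, define a function $U$ on the sites as follows.
\begin{itemize}
\item Along $\Gamma_{g'g}$ it increases by $21/20$ per edge, with opposite values at the ends of the crossing edge.
\item The remaining sites on the buses of $\omega$, $i_g$ and $i_{g'}$ form four intervals. Each contains the third vertex of exactly one triangle that has an edge on $\Gamma_{g'g}$. On that interval, $U$ equals its mean over this edge.
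\item On the buses of all other elements of $I$, $U=0$. On the bus of a word $\omega'\ne\omega$,
\[
U=\tfrac L2\big(\one_{\omega_g'=\omega_g}-\one_{\omega_{g'}'=\omega_{g'}}\big).
\]
\item On each remaining wire, the two sites next to its ends receive the mean of $U$ over the other two vertices of their triangles. In between, $U$ is affine in arclength.
\end{itemize}
Then $U=O(\tau L)$ on the bus of $\omega$, and $U=\pm\frac{21}{20}L+O(\tau L)$ on the buses of $i_g$ and $i_{g'}$ respectively. Call an edge \emph{bad} for $(g,g')$ if it joins two interior sites of a wire of a word $\omega'\ne\omega$ that agrees with $\omega$ at both $g$ and $g'$. On a remaining wire, the slope of $U$ is at most $\frac{21}{20}+O(\tau)$ if the wire has bad edges, and at most $\frac{11}{20}+O(\tau)$ otherwise. For small $\tau$, therefore:
\begin{itemize}
\item $U$ has oscillation at most $3L$ and varies by at most $11/10$ along every edge;
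\item $U$ varies by at most $3/4$ along every edge that is neither bad nor on $\Gamma_{g'g}$.
\end{itemize}

Write $\chi(a)=\one_{T_ga\ne T_{g'}a}$. For $a,a'\in S_\omega$, put $y=T_ga$ and $y'=T_{g'}a'$, and define
\[
r_{g'g}(a',a)=|y-y'|^2-\big(U(y)-U(y')\big)+\tfrac1{40}\big(\chi(a)+\chi(a')\big).
\]
For $g=g'$ take $U=0$. The function $r_{g'g}$ vanishes when $a=a'$. It differs from $|T_ga-T_{g'}a'|^2$ by a function of $a$ plus a function of $a'$. We claim that
\begin{equation}\label{eq:slack}
r_{g'g}(a',a)\ge\tfrac1{80}|a-a'|^2-\tfrac18\,\one\big\{\{a,a'\}\text{ is a bad edge for }(g,g')\big\}.
\end{equation}
This is clear if $g=g'$ or $a=a'$. Otherwise there are four cases.
\begin{itemize}
\item If $y=y'$, injectivity gives $\chi(a)=\chi(a')=1$. So $r_{g'g}=1/20$, while $|a-a'|\le2$.
\item If $\{y,y'\}$ is a bad edge, then $a=y$ and $a'=y'$, and $r_{g'g}\ge-1/10$.
\item If $(y',y)$ is any other edge, it is not a forward edge of $\Gamma_{g'g}$, because that would force $a=a'$. So $r_{g'g}\ge1/4$, while $|a-a'|\le3$.
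\item If $\rho(y,y')\ge2$, then \eqref{eq:net} gives $r_{g'g}\ge(1-\frac{11}{10}\cdot\frac45)|y-y'|^2\ge|a-a'|^2/75$.
\end{itemize}

An interior site of a wire determines the word $\omega'$. Hence, for fixed $g$ and $a$,
\begin{equation}\label{eq:few}
\text{there are at most $h/80$ indices $g'$ such that $a$ lies on a bad edge for $(g,g')$.}
\end{equation}

\smallskip\emph{Step 3: the variance inequality.} Let $a_1,\dots,a_h\in S_\omega$ be arbitrary. Let $M$ be the set of $g$ such that the value $a_g$ occurs at most $h/2$ times in this list. At least $|M|h/2$ ordered pairs $(g,g')$ have $a_g\ne a_{g'}$, so $\sum_{g,g'}|a_g-a_{g'}|^2\ge|M|h/2$. Each such pair has a member in $M$. By \eqref{eq:few}, the edge $\{a_g,a_{g'}\}$ is bad for at most $|M|h/40$ ordered pairs. So \eqref{eq:slack} gives
\begin{equation}\label{eq:sumslack}
\sum_{g,g'}r_{g'g}(a_{g'},a_g)\ge\frac1{160}\sum_{g,g'}|a_g-a_{g'}|^2.
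\end{equation}

Let $\mu\in\cP_2(\R^D)$. Couple $x\sim\mu$ optimally with each $\nu_{i_g}$, and write the partner of $x$ as $y_g=T_ga_g$. Each $a_g$ is uniform on $S_\omega$. Put $\bar y=\frac1h\sum_gy_g$, and
\[
\Delta=\frac1{h^2}\sum_{g,g'}\E|a_g-a_{g'}|^2,\qquad V=\frac1{2h^2}\sum_{g,g'}\int|T_g-T_{g'}|^2\ud\mu_\omega.
\]
The two properties of $r_{g'g}$ noted before \eqref{eq:slack} show that
\[
\E|y_g-y_{g'}|^2=\int|T_g-T_{g'}|^2\ud\mu_\omega+\E\,r_{g'g}(a_{g'},a_g).
\]
Together with \eqref{eq:sumslack}, this yields
\[
F_{P_\omega}(\mu)=\E|x-\bar y|^2+\frac1{2h^2}\sum_{g,g'}\E|y_g-y_{g'}|^2\ge V+\E|x-\bar y|^2+\frac{\Delta}{320}.
\]
On the other hand, $|\bar y-\bar Ta_{g'}|^2\le\frac9h\sum_g|a_g-a_{g'}|^2$, so
\[
W_2^2(\mu,\mus_\omega)\le\frac1h\sum_{g'}\E|x-\bar Ta_{g'}|^2\le2\,\E|x-\bar y|^2+18\Delta.
\]
Thus $F_{P_\omega}(\mu)\ge V+W_2^2(\mu,\mus_\omega)/5760$. The couplings $(\bar T,T_g)$ show that $F_{P_\omega}(\mus_\omega)\le V$. Hence $\mus_\omega$ is the unique barycenter, $\sigma^2=V$, and (1) holds.

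\smallskip\emph{Step 4: regularity.} Fix $g$, and put $x_a=\bar Ta$ and $y_a=T_ga$. The average of $r_{g'g}(a',a)$ over $g'$ equals $-2\langle x_{a'},y_a\rangle$ plus a function of $a$ plus a function of $a'$. It vanishes when $a=a'$. So it equals $2(f_{a'}-f_a-\langle y_a,x_{a'}-x_a\rangle)$ for some numbers $f_a$. By \eqref{eq:slack} and \eqref{eq:few},
\[
f_{a'}-f_a-\langle y_a,x_{a'}-x_a\rangle\ge\frac12\Big(\frac1{80}-\frac1{640}\Big)|a-a'|^2\ge\frac{|x_a-x_{a'}|^2+|y_a-y_{a'}|^2}{3600}.
\]
This implies \eqref{eq:thg} with $\alpha=1/\beta=10^{-4}$, and proves (2).

\smallskip\emph{Step 5: the risk.} Each path $\Gamma_{g'g}$ has $(2+O(\tau))L$ edges, and $1/h\le\tau$. Hence $\sigma^2=(1+O(\tau))L/N$. The map $\bar T$ moves at most $\tau L$ sites on the bus of $\omega$, each by at most $1$. It moves at most $2hL$ other sites, each by $1/h$. Hence $W_2^2(\mu_\omega,\mus_\omega)\le3\tau L/N$.

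The roots of distinct words are at graph distance at least $2L$. Let $f$ be the graph distance to the root of $\omega$, truncated at $2L$. By \eqref{eq:net}, $|f(a)-f(b)|\le|a-b|^2$ on sites. Testing against $f$ gives $W_2^2(\mu_\omega,\mu_{\omega'})\ge2L/N$ for $\omega'\ne\omega$.

Now draw $\omega$ uniformly, draw the sample from $P_\omega$, and draw $\omega'$ independently from the posterior. The sample reveals at most $n$ letters of $\omega$, at positions independent of $\omega$. So $\mathbb P(\omega'=\omega)\le q^n/2^h\le\tau$. By \eqref{eq:sturm}, $\E W_2^2(\hat\mu,\mu_\omega)\ge(1-\tau)L/N$. Therefore
\[
\E W_2^2(\hat\mu,\mus_\omega)\ge\big(\sqrt{1-\tau}-\sqrt{3\tau}\big)^2\frac LN.
\]
For small $\tau$, this gives (3) for some $\omega$.

Finally, the network lies in a ball of radius $2L$, and $N\le CG^2L$. After rescaling to the unit ball, $1/\sigma\le CGL\le CG^3/\tau^2\le e^{n/c_\eps}$ for a suitable $c_\eps$. Properties (1)--(3) are invariant under dilation, and $P_\omega\in\cC_D(A)$ when $n\le c_\eps\log A$.
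\end{proof}

\subsection{Other notions of mean}

An arbitrary map $B$ cannot be computed on any example, so the usual testing arguments are not available. We use instead the Markov chain that alternates between drawing a sample and redrawing the parameter from its posterior. Eaton \cite{Ea} used this chain to study admissibility. If $B$ can be estimated accurately, it moves slowly along the chain, and nonnegative curvature limits how far it can travel.

Let $(\Theta,\Xi)$ be a pair of random variables, with $\Theta$ taking finitely many values. Start from $\Theta_0$ distributed as $\Theta$. Given $\Theta_t$, draw $\Xi_t$ from the law of $\Xi$ given $\Theta=\Theta_t$, and then draw $\Theta_{t+1}$ from the law of $\Theta$ given $\Xi=\Xi_t$.

\begin{lem}\label{lem:chain}
For all measurable maps $f,f'$ with values in $\cP_2(\R^D)$, and every power of two $T$,
\[
\E W_2^2\big(f(\Theta_0),f(\Theta_T)\big)\le2T\,\E W_2^2\big(f(\Theta),f'(\Xi)\big).
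\]
\end{lem}

\begin{proof}
The variables $\Theta_0,\Theta_1$ are i.i.d.\ given $\Xi_0$, so the case $T=1$ is \eqref{eq:sturm}. The chain is stationary and reversible, so $\Theta_0,\Theta_{2T}$ are i.i.d.\ given $\Theta_T$. By \eqref{eq:sturm}, doubling $T$ at most doubles the left side.
\end{proof}

The doubling step is the familiar link between nonnegative curvature and Ball's Markov type $2$ \cite{Ba,Oh}.

\begin{proof}[Proof of Theorem~\ref{thm:nomean}]
Fix $\eps>0$ and a power of two $T$. Let $Y=(\mathbb Z/8T\mathbb Z)^N$, with $\rho$ the maximum of the cyclic distances of the coordinates. Take $\iota$ as in \eqref{eq:ann}. For $\theta\in Y$, let $P_\theta$ be the law of $\iota(\theta+\zeta)$, with $\zeta$ uniform on $\{\pm1\}^N$. Then
\[
0<\sigma^2(P_\theta)\le F_{P_\theta}(\iota(\theta))\le1+\eps.
\]
Draw $\theta$ uniformly, and let $y_t=\theta+\zeta_t$ for $0\le t\le n$, with independent $\zeta_t$. The observations are $\nu_t=\iota(y_t)$ for $t\ge1$. Let $\Xi$ consist of $y_1,\dots,y_n$ and the randomness of the estimator. In the chains below, the $N$ coordinates evolve independently, with a law that does not depend on $N$. With positive probability, $y_1,\dots,y_n$ take a common value $v$ in a given coordinate. The posterior of that coordinate of $\theta$ is then uniform on $\{v-1,v+1\}$.

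(1) Take $T=1$ and $\Theta=y_0$. In the situation just described, the coordinate of $y_0$ equals each of $v-2$ and $v+2$ with conditional probability $1/4$. Hence $\rho(\Theta_0,\Theta_1)=4$ with probability tending to one as $N\to\infty$. Lemma~\ref{lem:chain} gives
\[
\E F_{P_\theta}(\hat\mu)=\E W_2^2(\iota(y_0),\hat\mu)\ge2-o(1).
\]
Letting $N\to\infty$ and $\eps\to0$ proves the lower bound. Conversely, $\E F_P(\nu_1)\le2\sigma^2$ by \eqref{eq:sturm}.

(2) Fix an estimator, and let $r=\sup_P\E W_2^2(\hat\mu,B(P))/\sigma^2$. Take $\Theta=\theta$ and $f(\theta)=B(P_\theta)$. The triangle inequality in $L^2(P_\theta)$ gives
\[
W_2(f(\theta),\iota(\theta))\le C_1:=(1+\sqrt{C_0})\sqrt{1+\eps}.
\]
With positive probability, a given coordinate of the chain increases by $2$ at each of the first $T$ steps. Hence $\rho(\Theta_0,\Theta_T)\ge2T$ with probability tending to one as $N\to\infty$. By \eqref{eq:ann} and Lemma~\ref{lem:chain},
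\[
\sqrt{2T}-2C_1\le\sqrt{2T(1+\eps)r}.
\]
Letting $T\to\infty$ and then $\eps\to0$ gives $r\ge1$.
\end{proof}

\end{document}
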